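\documentclass{amsart}
\usepackage{amssymb,amsmath}
\newcommand{\BB}{\mathbb{B}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\GG}{\mathcal{G}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\W}{\mathcal{W}}
\newcommand{\piorb}{\pi_1^{\rm orb}}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\Lk}{\operatorname{Lk}}
\newcommand{\Br}{\operatorname{Br}}
\newcommand{\n}[1]{\mathsf{#1}}
\newcommand{\wh}{\widehat}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}

\begin{document}
\title[Relations for a complex hyperbolic braid group]{Relations for a complex hyperbolic braid group, and the monstrous proposal}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove Allcock's ``monstrous proposal'': a certain braid group coming from complex hyperbolic $13$-space becomes the bimonster when the squares of its meridians are killed. Allcock and Basak found generators for this group, and later showed that the quotient is the bimonster or $\Z/2$. We show that all the relations of the group are visible in a neighborhood of the moduli space of cubic threefolds, which has codimension $3$ in the ball quotient. The proof is an induction over the intersections of mirrors. It uses the Lefschetz hyperplane theorem and modular forms attached to the Coxeter--Todd and Barnes--Wall lattices.
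\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\noindent
A complex hyperbolic braid group is the orbifold fundamental group of what remains of a ball quotient when the mirrors of its reflections are removed. Generators for such a group can sometimes be found by shortening loops. Relations are harder, because after finding some one must still prove that there are no others. We address this problem for the group that appears in Allcock's conjecture about the monster simple group $\mathbb M$.

Let $\E$ be the ring of Eisenstein integers and $\theta=\sqrt{-3}$. Let $L$ be the hermitian $\E$-lattice of signature $(13,1)$ with $L=\theta L^*$. Its isometry group $\Gamma$ acts on the ball $\BB^{13}$ of negative lines in $L\otimes\C$. A root is a lattice vector of norm $3$. Each root defines a triflection (a complex reflection of order $3$), whose fixed hyperplane is called a mirror. Writing $\HH$ for the union of the mirrors, our group is
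\[
G=\piorb\bigl((\BB^{13}-\HH)/P\Gamma\bigr).
\]
A meridian is an element of $G$ freely homotopic to a small positive loop around a generic point of $\HH/P\Gamma$. Let $N$ be the subgroup generated by the squares of all meridians. The monstrous proposal \cite{A2} is the conjecture that $G/N$ is the bimonster $B=(\mathbb M\times\mathbb M)\rtimes\Z/2$.

Allcock and Basak \cite{AB1,AB2} proved that $G$ is generated by $26$ meridians, indexed by the points and lines of $P^2\F_3$. These satisfy the Artin relations of the incidence graph \cite{Ba2}. Heckman \cite{He} proposed a geometric source for further relations, and Allcock and Basak \cite[Thm.~1.1]{AB3} proved that $G/N$ is either $B$ or $\Z/2$. In the other direction, Looijenga \cite{Lo} constructed a connected covering with deck group $B$ over an open subset of the orbifold, around the locus of cubic threefolds. The conjecture is recorded as open in \cite{ABL,BM}. We prove it.

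\begin{theorem}[Main theorem]\label{t-main}
$G/N$ is isomorphic to the bimonster.
\end{theorem}

This follows from a result that locates the relations of $G$ as well as its generators. Write $L_3$ for the Eisenstein form of the $E_6$ root lattice. Each copy of $L_3$ in $L$ is orthogonal to a $10$-ball, the one that uniformizes the moduli space of cubic threefolds. Let $\BB_0$ be the complement in $\BB^{13}$ of an invariant family of small open horoballs at the cusps.

\begin{theorem}[Where the relations lie]\label{t-relations}
Let $U\subseteq\BB_0$ be an invariant regular neighborhood of the union of these $10$-balls. Then the pair $(\BB^{13}-\HH,\,U-\HH)$ is $2$-connected. In particular
\[
\piorb\bigl((U-\HH)/P\Gamma\bigr)\longrightarrow G
\]
is an isomorphism, and every orbifold covering of $(U-\HH)/P\Gamma$ extends over $(\BB^{13}-\HH)/P\Gamma$.
\end{theorem}

Theorem~\ref{t-pushout} refines this to a description of $G$ as a pushout. We do not convert that description into a list of words in the $26$ meridians.

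Here is the idea. The mirrors form the zero set of a modular form \cite{A1,Bo}. By the Lefschetz theorem, loops and disks in $\BB^{13}-\HH$ can therefore be pushed close to $\HH$. One can repeat this inside a mirror, then inside an intersection of mirrors, and so on, as long as the dimension is at least $3$. The difficulty is to steer toward the $10$-balls before the dimension runs out. Section~\ref{s-faces} sets up the bookkeeping and section~\ref{s-induction} carries out the induction. The steering is done by modular forms that vanish on some hyperplanes and not on others, which we construct in the appendix. Section~\ref{s-reduction} finishes the proof of theorem~\ref{t-relations}, and section~\ref{s-cover} maps $G$ onto $B$.

The new ingredient is theorem~\ref{t-relations}. The covering in section~\ref{s-cover} is of the kind first found by Looijenga \cite{Lo}, and we claim no novelty for its existence. We give a construction because we need it on a precisely specified subspace. Looijenga also uses the Lefschetz theorem, on the moduli space of cubic threefolds. The role of the subgroup $S_5\times S_{12}$ of $B$ comes from \cite{CNS,CP}. Our passage through larger and larger systems of orthogonal roots is modeled on the use of cut systems for mapping class groups \cite{HT}.

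\section{Background, conventions, notation}

\subsection{Eisenstein lattices}\label{ss-lattices}
All our $\E$-lattices have inner products in $\theta\E$. Such a lattice $K$ is an even $\Z$-lattice $K_\Z$ under $\frac23\operatorname{Re}\langle\,|\,\rangle$, with dual $K^\vee=\theta K^*$. An indefinite lattice with $K=K^\vee$ is determined by its signature \cite[Lemma~2.6]{Ba1}. We write $H$ for the one of signature $(1,1)$. A positive definite lattice spanned by roots is an orthogonal sum of the following four \cite[Thm.~3]{A3}. The subscript is the rank.
\[
\begin{array}{l|cccc}
K&L_1&L_2&L_3&L_4\\ \hline
K_\Z&A_2&D_4&E_6&E_8\\
\text{number of mirrors}&1&4&12&40\\
K^\vee/K&\F_3&\F_4&\F_3&0\\
\text{minimal norm of each nonzero coset}&1&3/2&2&
\end{array}
\]
We use some standard facts about them. Two nonproportional roots of $L_2$ span it, so they are not orthogonal. In $L_3$ and $L_4$, the roots not orthogonal to a given root have full rank. Also, in these two lattices a set of at most two orthogonal roots extends to a set of three, and any three orthogonal roots span an index $3$ sublattice of a copy of $L_3$.

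Let $W(K)$ be the group generated by the triflections of $K$. Then $\Aut L_3=W(L_3)\times\{\pm1\}$ and $\Aut L_4=W(L_4)$. The latter is transitive on the copies of $L_3$ in $L_4$, with stabilizer generated by $W(L_3)$ and scalars. The mirror complement in $L_n\otimes\C$, modulo $W(L_n)$, has fundamental group the braid group $\Br_{n+1}$ \cite{OS}.

Every $L_4$ in $L$ is an orthogonal summand, and $L\cong L_4^3\oplus H$. By uniqueness, $\Gamma$ is transitive on ordered tuples of mutually orthogonal copies of $L_4$, of any given length. It is also transitive on mirrors \cite{Ba1}, so all meridians are conjugate.

\subsection{Flats and cusps}\label{ss-flats}
A \emph{flat} is $\BB^{13}$ or a nonempty intersection of mirrors. Its root lattice is spanned by the roots orthogonal to it. We write $F_R$ for the flat with root lattice $R$, and $F^\circ$ for a flat $F$ minus its proper subflats. A \emph{hyperplane} of $F$ means a subflat of codimension $1$.

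A cusp is given by a primitive null vector $\rho\in L$. Its root lattice is that of $\Lambda_\rho=\rho^\perp/\E\rho$, which is $L_4^3$, $L_3^4$, $L_2^6$, $L_1^{12}$ or $0$ \cite[Thm.~4]{A3}. In the last case $\rho$ is a Leech cusp, and it lies on no mirror. Flats and cusps together are called \emph{strata}, and are ordered by inclusion of closures.

A stratum is \emph{special} if its root lattice contains $L_3$, and \emph{ordinary} otherwise. The set $\GG$ of special strata is closed under passing to smaller strata. An ordinary flat has root lattice $L_1^aL_2^b$, and we call $(a,b)$ its type. We call it \emph{primitive} if this is a primitive sublattice of $L$.

\begin{lemma}[Glue]\label{l-glue}
Let $F=F_R$ be an ordinary flat of type $(a,b)$.
\begin{enumerate}
\item The primitive closure of $R$, modulo $R$, is the sum of a code in $\F_3^a$ with nonzero weights ${}\geq6$ and a code in $\F_4^b$ with nonzero weights ${}\geq4$.
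\item If $F$ is primitive then $a+b\leq7$ and $a+3b\leq14$. Hence $\dim F\geq3$.
\item If $F$ is primitive then each special cusp of $F$ lies on a special subflat of $F$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) The closure lies in $R^\vee$. A word of weight $w$ has a representative of norm $w$, respectively $3w/2$. This norm is divisible by $3$. It is not $3$, because every root in the closure lies in $R$.

(2) The module $R^\vee/R=\F_3^a\oplus\F_4^b$ is isomorphic to the discriminant module of $R^\perp$, which has at most $14-a-2b$ generators. This gives both inequalities. Adding them gives $a+2b\leq10$.

(3) Let $\rho$ be the cusp. Then $R$ embeds in $\Lambda_\rho$, whose root lattice has at least three summands $C$, each $L_3$ or $L_4$. Suppose the part of $R$ lying in some $C$ is primitive in $C$. Then it extends to a lift of $C$ to $\rho^\perp$, and this lift together with $R$ defines the desired flat. Otherwise every $C$ receives $L_1^3$ or $L_2^2$ from $R$, since glue vectors have norm divisible by $3$. Then $a+b\geq8$ or $a+3b\geq15$, contrary to (2).
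\end{proof}

An ordinary hyperplane of a primitive flat of type $(a,b)$ has type $(a+1,b)$ or $(a-1,b+1)$. In the first case it can fail to be primitive only through ternary glue, which requires $a\geq5$. In the second case it can fail only through quaternary glue, which requires $b\geq3$.

\subsection{Orbifold fundamental groups}
By $\piorb(X/A)$ we mean the fundamental group of the Borel construction, whenever $X/A$ is connected. Homomorphisms from it to a group $B$ correspond to $A$-equivariant principal $B$-bundles over $X$.

Suppose $M$ is $L_4$ or $L_4^k\oplus H$. Let $M^\circ\subseteq M\otimes\C$ consist of the vectors orthogonal to no root of $M$, required to have negative norm if $M$ is indefinite. Put $\Pi(M)=\piorb(M^\circ/\Aut M)$. Scalar rotation through $\pi/3$ defines a central element $z_M$, and $G=\Pi(L)/\langle z_L\rangle$.

\subsection{The Deligne--Mostow ball}\label{ss-DM}
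Let $M=L_4^2\oplus H$, with ball $\BB^9$. We use the following form of the Deligne--Mostow theorem \cite{DM,Th}; see also \cite[Sec.~5]{A1} and \cite{AB3}.

The quotient $\BB^9/P\Aut M$ is the moduli space of unordered $12$-tuples in $\C P^1$ with multiplicities at most $5$. Multiplicities $n_1,n_2,\dots$ correspond to the root lattice $\bigoplus L_{n_i-1}$, and the local groups $\Br_{n_i}$ braid the colliding points. Each $F^\circ$ is an orbifold cover of the moduli space of configurations with the corresponding multiplicities. For $F=\BB^9$ the quotient orbifold is the moduli orbifold of $12$ distinct points. So $\Pi(M)/\langle z_M\rangle$ is the mapping class group of the $12$-pointed sphere, and meridians correspond to half-twists.

\subsection{Cubic threefolds}\label{ss-cubics}
Let $M=L_1\oplus L_4^2\oplus H$. Remove from its $10$-ball the hyperplanes orthogonal to roots, and divide by $P\Aut M$. The result is the moduli orbifold of smooth cubic threefolds $T$ \cite{ACT,Zh}. A root $r$ with $\langle r|M\rangle=\theta\E$ is called nodal. Generic points of its hyperplane correspond to cubics with one node. Generic points orthogonal to an $L_2$ correspond to cubics with one $A_2$ singularity \cite{ACT}.

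The orbifold fundamental group acts on the symplectic space $V=H^3(T;\F_2)\cong\F_2^{10}$. It preserves a quadratic form $q$ refining the intersection form \cite{Be}. By the Picard--Lefschetz formula, a meridian around a nodal hyperplane acts by a transvection. The two standard meridians at an $A_2$ singularity act by transvections in vectors with inner product $1$.

\subsection{The bimonster}\label{ss-bimonster}
The diagram $Y_{555}$ has a central node $\n a$ and three arms $\n b_i,\n c_i,\n d_i,\n e_i,\n f_i$. The bimonster is the quotient of its Coxeter group by the relation $(\n a\n b_1\n c_1\n a\n b_2\n c_2\n a\n b_3\n c_3)^{10}=1$ \cite{Iv,No}. The chain
\begin{equation}\label{e-chain}
\n f_2,\n e_2,\n d_2,\n c_2,\n b_2,\n a,\n b_3,\n c_3,\n d_3,\n e_3,\n f_3
\end{equation}
generates $S_{12}$. We identify its $k$th node with the transposition $(k,k+1)$.

The chain and $\n b_1$ generate the subgroup $Y=Y_{551}$. This is the full orthogonal group $O^-_{10}(2){:}2$ of a $10$-dimensional quadratic space $V_0$ over $\F_2$ \cite[pp.~232--233]{ATLAS}, \cite{CNS}. Each node $y$ is the transvection in a vector $u_y$. (It is an outer involution centralized by an $S_{10}$, and only transvections have this property.) Two of these vectors have inner product $1$ just if their nodes are joined. Deleting $\n b_2$ from \eqref{e-chain} leaves the diagram $A_4A_6$, whose Gram matrix is invertible mod $2$. So the remaining ten vectors form a basis of $V_0$.

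The element $w_0\colon k\mapsto13-k$ of $S_{12}$ reverses the chain. It fixes $u_{\n b_1}$, since that vector is determined by its inner products with the chain. So conjugation by $w_0$ exchanges the last two arms and fixes the first. The presentation of $B$ is cyclically symmetric and $B$ has trivial center. We therefore obtain a homomorphism $s\colon S_3\to B$ that permutes the arms, with $s(23)=w_0$.

\section{Neighborhoods of flats and their connectivity}\label{s-faces}

\noindent
A neighborhood of a union of strata, with the mirrors removed, is assembled from one product piece for each stratum. In this section we describe the pieces and the three cases of the Lefschetz theorem that we need. We work in the ball rather than its quotient.

Say that a pair $(X,A)$ has \emph{depth} at least $k$ if it is $(k-1)$-connected. That is, up to homotopy $X$ is got from $A$ by attaching cells of dimension at least $k$. This is no condition if $k\leq0$. Lower bounds on depth pass to covers and bundles, and they survive gluing and composition of inclusions. They add under the product $(X\times X',\,A\times X'\cup X\times A')$.

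Take the horoballs so small that their closures are disjoint and meet only the flats through their own cusps. Given a flat $F$, perform the real oriented blowup of $F\cap\BB_0$ along its proper subflats, in order of increasing dimension. The result is a manifold with corners $\wh F$, homotopy equivalent to $F^\circ$. It has one boundary face for each stratum $S<F$, and two faces meet just if their strata are nested. The face of $S$ is a product
\[
\wh S\times\Lk(S,F).
\]
If $S$ is a flat then $\Lk(S,F)$ is the blown-up normal sphere. If $S$ is a cusp then $\wh S$ is a point and $\Lk(S,F)$ is the blown-up horosphere. In both cases the link has faces indexed by the flats strictly between $S$ and $F$.

Let $\cS$ be a set of strata and $X$ one of these manifolds with corners. We write $\partial_\cS X$ for the union of the faces indexed by members of $\cS$, and $d_\cS(X)$ for the depth of $(X,\partial_\cS X)$. If $\cS$ is closed downward, then $\partial_\cS\wh F$ is homotopy equivalent to the part of $F^\circ$ in a regular neighborhood of the union of $\cS$.

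The face of a stratum $S\notin\cS$ meets $\partial_\cS\wh F$ in $(\partial_\cS\wh S\times\Lk)\cup(\wh S\times\partial_\cS\Lk)$. So adjoining $S$ to $\cS$ enlarges $\partial_\cS\wh F$ by a pair of depth at least
\begin{equation}\label{e-attach}
d_\cS(\wh S)+d_\cS\bigl(\Lk(S,F)\bigr).
\end{equation}
Strata of equal dimension have disjoint faces, so they may be adjoined simultaneously. We count cusps as having dimension $-1$.

A horosphere in $F$ is an $\mathbb R$-bundle over $\C^{\dim F-1}$. The hyperplanes through its cusp are the preimages of affine hyperplanes. A set of hyperplanes is \emph{essential} at the cusp if the normals of the corresponding affine hyperplanes span $\C^{\dim F-1}$. All sets of hyperplanes we use are invariant under a finite index subgroup of the stabilizer of $F$. Modular forms are taken with respect to such a subgroup and have positive weight.

\begin{lemma}[Lefschetz]\label{l-lef}
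Let $F$ be a flat.
\begin{enumerate}
\item If the zero set of a nonzero modular form on $F$, including cusps, is the union of a downward closed set $\cS$ of strata, then $d_\cS(\wh F)\geq\dim F$.
\end{enumerate}
Now let $\cS$ be the set of strata lying in members of a set $D$ of hyperplanes of $F$.
\begin{enumerate}
\setcounter{enumi}{1}
\item If $S\in\cS$ is a flat of codimension $j$ in $F$, then $d_\cS(\Lk(S,F))\geq j-1$.
\item If $D$ is essential at a cusp $S$, then $d_\cS(\Lk(S,F))\geq\dim F-1$.
\end{enumerate}
\end{lemma}

\begin{proof}
We use the following theorem \cite[II.1.2]{GM}, \cite{HL}. Let $X\subseteq\C P^m$ be a smooth connected quasiprojective variety, and let $Z_\delta$ be the $\delta$-neighborhood of an arbitrary hyperplane $Z$. Then for small $\delta$ the pair $(X,X\cap Z_\delta)$ has depth at least $\dim X$. It follows that the same holds for small regular neighborhoods of any effective ample divisor on a projective compactification of $X$.

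For (1), take $X$ to be the quotient of $F^\circ$ by a torsion-free finite index subgroup, inside its Baily--Borel compactification. For (2), take the complement of the projectivized normal arrangement in $\C P^{j-1}$; the link is a circle bundle over this, up to homotopy. For (3), divide $\C^{\dim F-1}$ by a lattice of translations to get an abelian variety. The image of $D$ is ample because $D$ is essential.
\end{proof}

\section{Pushing disks toward the special flats}\label{s-induction}

\noindent
Call an ordinary flat $F$ \emph{controlled} if
\[
d_\GG(\wh{F'})\geq3-k
\]
for every ordinary flat $F'\subseteq F$, where $k$ is its codimension in $F$. We care about $k=0$. The other cases are included so that the induction can run through the primitive flats only.

\begin{theorem}[Primitive flats]\label{t-controlled}
Every primitive flat is controlled. In particular $d_\GG(\wh{\BB^{13}})\geq3$.
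\end{theorem}

The next lemma is the inductive step. We will verify its hypotheses directly when the root lattice is small, and by means of a modular form when it is large.

\begin{lemma}[Descent to hyperplanes]\label{l-descent}
Let $F$ be an ordinary flat and $D$ a set of controlled primitive hyperplanes of $F$, possibly empty. Let $\W$ consist of the special strata of $F$ and the strata lying in members of $D$. Suppose that
\begin{enumerate}
\item[(i)] $d_\W(\wh{F'})\geq3-k$ for each flat $F'\subseteq F$ outside $\W$, of codimension $k$;
\item[(ii)] $D$ is essential at each ordinary cusp in $\W$.
\end{enumerate}
Then $F$ is controlled.
\end{lemma}

\begin{proof}
An ordinary flat in $\W$, of codimension $l$ in $F$, has codimension $l-1$ in a member of $D$. So it has $d_\GG\geq4-l$, which is more than required.

Now take $F'\notin\W$, of codimension $k\leq2$. By (i) it suffices to show that $(\partial_\W\wh{F'},\partial_\GG\wh{F'})$ has depth at least $3-k$. We adjoin the ordinary strata $S\in\W$ of $F'$ in order of decreasing dimension. When $S$ is adjoined, the smaller strata already present are the special ones. The larger ones already present are the flats containing $S$ and lying in the hyperplanes that $D$ cuts out on $F'$.

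If $S$ is a flat of codimension $j$ in $F'$, then lemma~\ref{l-lef}(2) bounds \eqref{e-attach} below by
\[
(4-k-j)+(j-1)=3-k.
\]
If $S$ is a cusp, then $D$ is nonempty, so $\dim F\geq4$ by lemma~\ref{l-glue}(2). The restriction of $D$ to $F'$ is still essential at $S$. So lemma~\ref{l-lef}(3) gives the lower bound $\dim F-k-1\geq3-k$.
\end{proof}

\begin{lemma}[Small root lattices]\label{l-small}
Let $F=F_R$ be primitive of type $(a,b)$ with $a+b\leq5$ and $b\leq3$. Let $D$ be the set of all its primitive hyperplanes. Then {\rm(i)} and {\rm(ii)} hold.
\end{lemma}

\begin{proof}
Let $\rho$ be an ordinary cusp of $F$, not a Leech cusp. The summands of $R$ map into distinct summands of its root lattice $L_1^{12}$ or $L_2^6$. So the image $\bar R\subseteq\Lambda_\rho$ contains every root in its rational span. The weight bounds in the proof of lemma~\ref{l-glue}(1) then show that $\bar R$ is primitive.

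Let $r\perp\rho$ be a root whose image is outside $\bar R$. Then $R+\E r$ and $R+\E(r+\rho)$ are the root lattices of two hyperplanes of the same type. Suppose neither is primitive. By the remark after lemma~\ref{l-glue}, they have glue at the same prime $p\in\{\theta,2\}$. So both $r$ and $r+\rho$ lie in $R+pL$, and $\rho=x+py$ with $x\in R$ and $y\in L$. Here $y\perp\rho$, so the primitivity of $\bar R$ gives $x\in pR$. This contradicts the primitivity of $\rho$. Hence one of these two parallel hyperplanes lies in $D$. The roots of $\Lambda_\rho$ have full rank, so (ii) holds. We have also shown that every cusp of $F$ other than a Leech cusp lies in $\W$.

Next we claim that every flat $F_{R'}\subseteq F$ outside $\W$ has dimension at least $3$. It is ordinary, so if every summand of $R'$ meets $R$ nontrivially then $R'$ has rank at most $2(a+b)\leq10$. Otherwise take a root $r$ in a new summand. The hyperplane $F\cap r^\perp$ is not in $D$. So $R=L_1^5$, and there is a ternary glue word supported on $r$ and all five summands of $R$. By lemma~\ref{l-glue}(1) these six roots span summands of $R'$. A further summand of $R'$ would give a second such word, and the sum or difference of the two would have weight at most $4$. So $R'=L_1^6$, proving the claim.

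Now take $F'\notin\W$. We pass from $\partial_\W\wh{F'}$ to $\wh{F'}$ by adjoining the flats $S\subseteq F'$ outside $\W$, this time in order of increasing dimension and ending with $F'$ itself. At each step all smaller strata except Leech cusps are present. These form the zero set of the modular form $\Phi_S$ from the appendix. By lemma~\ref{l-lef}(1), each step has depth at least $\dim S\geq3$. This proves (i).
\end{proof}

\begin{proof}[Proof of theorem~\ref{t-controlled}]
We induct on the dimension of the primitive flat $F$, so all its primitive hyperplanes may be assumed controlled. If $a+b\leq5$ and $b\leq3$, apply lemmas \ref{l-small} and~\ref{l-descent}.

Otherwise lemma~\ref{l-forms} provides a modular form $f$ on $F$. It vanishes only along special and primitive hyperplanes, and it vanishes on every special subflat. Let $D$ be the set of primitive hyperplanes on which it vanishes. The zero set of $f$ in the compactification has pure codimension $1$, so it is the closure of its zero set in $F$. By lemma~\ref{l-glue}(3) it is exactly the union of $\W$. If $F'\notin\W$ has codimension $k$, then $f|_{F'}\neq0$, so lemma~\ref{l-lef}(1) gives $d_\W(\wh{F'})\geq\dim F-k\geq3-k$. This is (i).

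At an ordinary cusp in $\W$ the form $f$ vanishes. Its first nonzero Fourier--Jacobi coefficient is therefore a theta function for an ample line bundle. By Hurwitz's theorem, the zeros of this function are the affine hyperplanes coming from $D$. Ampleness says that their normals span, which is (ii). Lemma~\ref{l-descent} completes the induction.
\end{proof}

\section{Reduction to two moduli spaces}\label{s-reduction}

\noindent
Most of the special strata are superfluous. Let $\GG_4$ be the set of flats whose root lattice contains $L_4$, and put $P=\partial_{\GG_4}\wh{\BB^{13}}$. For $K\cong L_3$ in $L$, let $Q_K$ be the face of $\wh{\BB^{13}}$ indexed by $F_K$, and let $\Gamma_K$ be its stabilizer. From now on we pull these spaces back to $L^\circ$, so that $\Gamma$ acts in place of $P\Gamma$. We thicken them to collars when choosing basepoints.

\begin{theorem}[A pushout]\label{t-pushout}
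$\Pi(L)$ is the pushout of
\[
\piorb(P/\Gamma)\longleftarrow\piorb\bigl((Q_K\cap P)/\Gamma_K\bigr)\longrightarrow\piorb(Q_K/\Gamma_K).
\]
\end{theorem}

We must understand how the $10$-balls meet each other. It helps that their pairwise orthogonal intersections are Deligne--Mostow balls.

\begin{lemma}[Two or three copies of $L_3$]\label{l-two}
A flat $F$ with root lattice $L_3^2$ has $d_{\GG_4}(\wh F)\geq2$, and its orthogonal lattice $(L_3^2)^\perp$ contains a copy of $L_4$. A flat with root lattice $L_3^3$ has $d_{\GG_4}\geq1$.
\end{lemma}

\begin{proof}
The lattice $L_3^2$ is primitive, since its nonzero cosets have norms prime to $3$. Put $M=(L_3^2)^\perp$. The discriminant forms of $L_3^2$ and $L_1^2$ are isometric, both being anisotropic planes over $\F_3$. So we may glue $M$ to $L_1^2$ instead, and by uniqueness the result is $L_4^2\oplus H$. This identifies $F$ with the flat of $\BB^9$ that parameterizes two double points and eight simple points.

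A hyperplane of $F$ in $\BB^{13}$ is orthogonal to a root of $M$ or to a norm $1$ vector of $M^\vee$. So it is also a hyperplane of $F$ in $\BB^9$. The norm $1$ vectors give the hyperplanes where one $L_3$ grows to an $L_4$. In $\BB^9$ these are the ones where the two double points collide. The copies of $L_4$ in $M$ give the flats where five simple points collide; in particular such copies exist. The members of $\GG_4$ in $F$ are the subflats of these two kinds of flat.

Let $F^{\circ\circ}$ be the complement in $F$ of its hyperplanes in $\BB^9$. It is the complement of a divisor in $F^\circ$. So it suffices to show that the deleted neighborhood of our flats has connected preimage in the universal cover of $F^{\circ\circ}$, which is the Teichm\"uller space of a $10$-pointed sphere. Each component of the preimage contains the region where some curve is short, enclosing either the two double points or five simple points. Two disjoint curves, one of each kind, give the same component, since their flats meet.

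So it suffices to show that the disjointness graph on such curves is connected. Number the double points $1,2$. The mapping class group preserving $\{1,2\}$ is transitive on the edges of the graph. In terms of the standard half-twists it is generated by $t_1,t_2^2,t_3,\dots,t_9$. Each generator fixes the curve around $\{1,2\}$ or the curve around $\{6,\dots,10\}$, and these two curves form an edge. Connectedness follows.

Finally, a third $L_3$ lies in $M$. The corresponding flat of $\BB^9$ has root lattice $L_1^2L_3$ or $L_1L_4$, hence multiplicities $(2,2,4,1^4)$ or $(5,2,1^5)$. In either case there is a further degeneration in which five of the original simple points collide. So the flat contains a member of $\GG_4$.
\end{proof}

\begin{lemma}[Orbits]\label{l-orbits}
$\Gamma$ is transitive on the copies $K$ of $L_3$, and each lies in a copy of $L_4$. Writing $E,E'$ for orthogonal copies of $L_4$, the group $\Gamma_K$ is transitive on each of the sets
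\[
\{E\supset K\},\quad\{E\perp K\},\quad\{(E,E'):E\supset K\},\quad\{(E,E'):E,E'\perp K\}.
\]
\end{lemma}

\begin{proof}
The lattice $K^\perp$ is indefinite of rank at least $3$, so it contains a null vector. The cusp is special, and lifting a summand of its root lattice shows that $K$ is orthogonal to an $L_4$ or an $L_3$. By lemma~\ref{l-two} it is orthogonal to some $E\cong L_4$ in both cases. In the Deligne--Mostow ball of $E^\perp$, the multiplicities $(4,1^8)$ define a single orbit of flats, as do $(5,4,1^3)$. Also a $4$-fold point degenerates to a $5$-fold point. The lemma follows from this and the transitivity statements in section~\ref{ss-lattices}.
\end{proof}

\begin{proof}[Proof of theorems \ref{t-relations} and~\ref{t-pushout}]
Start with $\GG_4$ and the flats $F_K$. Adjoin the other special flats in order of decreasing dimension, and then the special cusps. We claim that each step has depth at least $3$.

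A flat $S$ to be adjoined has root lattice $L_3^c\oplus R'$, where $R'$ is a sum of copies of $L_1$ and $L_2$. Record the lengths of the components of a normal vector in the $c$ copies of $L_3\otimes\C$, and in $R'\otimes\C$ if $R'\neq0$. This identifies the link, up to homotopy, with the product of a connected space and a simplex. The special flats containing $S$ correspond to $c$ facets of the simplex. If $R'\neq0$ then the union of these facets is contractible, and the step is a homotopy equivalence. If $R'=0$ then the union is the whole boundary, and \eqref{e-attach} is at least $d_{\GG_4}(\wh S)+c-1$. Here $c\geq2$, so this is at least $3$ by lemma~\ref{l-two}.

The link of a special cusp is, up to homotopy, a product of at least three connected affine arrangement complements. There is one for each summand of its root lattice. The special flats consist of the points having some coordinate in a special flat of its factor. So the pair in question is a product of at least three pairs of depth at least $1$. This proves the claim.

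Theorem~\ref{t-relations} follows from theorem~\ref{t-controlled} and the step that adjoins the cusps. Using all the steps shows that $P\cup\bigcup_KQ_K$ carries the whole orbifold fundamental group. The $Q_K$ are disjoint and form one orbit. The quotients $P/\Gamma$ and $(Q_K\cap P)/\Gamma_K$ are connected, by lemma~\ref{l-orbits}. Van Kampen's theorem now gives theorem~\ref{t-pushout}.
\end{proof}

\section{Mapping onto the bimonster}\label{s-cover}

\noindent
In this section we prove theorem~\ref{t-main} by mapping the groups in theorem~\ref{t-pushout} compatibly to $B$. The map on $P$ records how the twelve Deligne--Mostow points are permuted. The map on $Q_K$ is the mod $2$ monodromy of cubic threefolds.

For $E\cong L_4$, let $P_E$ be the union of the faces of all flats contained in $F_E$. These sets cover $P$. Several of them meet just if the lattices are mutually orthogonal. Write $L=E_1\oplus E_2\oplus E_3\oplus H$, with the $E_i$ identified so that $S_3\subseteq\Gamma$ permutes them. Denote its transpositions by $\sigma_{ij}$. Take an $S_3$-fixed basepoint $(v,v,v,h)$, with $h\in H^\circ$ and $v\in L_4^\circ$ small.

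For $\emptyset\neq I\subseteq\{1,2,3\}$ let $M_I$ be the orthogonal complement of the $E_{i}$, $i\in I$. A mirror meeting $F_{E_i}$ has its root in $E_i$ or $E_i^\perp$. So $\bigcap_{i\in I}P_{E_i}$ is connected. Its quotient by the group preserving each of these $E_i$ has orbifold fundamental group
\[
J_I=\prod_{i\in I}\Pi(E_i)\times\Pi(M_I).
\]
We suppress the natural maps among these groups. Since $\sigma_{23}$ fixes the basepoint, it is also an element of $\Pi(M_1)$.

\begin{lemma}[The map near the $9$-balls]\label{l-P}
There is a surjection $\phi\colon\piorb(P/\Gamma)\to B$ with the following properties. It agrees with $s$ on $S_3$. It maps $\Pi(M_1)$ onto the group $S_{12}$ of \eqref{e-chain}, by permuting the twelve points. It maps $\Pi(E_1)$ onto $\langle\n c_1,\n d_1,\n e_1,\n f_1\rangle$, and it kills $z_L$.
\end{lemma}

\begin{proof}
It suffices to define $\phi$ on $J_1$ so that
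\begin{enumerate}
\item $\phi(\sigma_{23})=s(23)$;
\item $\phi(\sigma_{12}\,g\,\sigma_{12})=s(12)\,\phi(g)\,s(12)$ for all $g\in J_{12}$.
\end{enumerate}
Indeed, (1) lets us transport $\phi$ to $J_2$ and $J_3$ by $S_3$, and (2) says that these three maps agree on the $J_{ij}$. They define equivariant $B$-bundles over all the $P_E$. We glue the three bundles over the $P_{E_i}$ by the identity at the basepoint, and extend equivariantly. The cocycle condition holds because the triple intersections are connected and are all equivalent under $\Gamma$.

The basepoint determines twelve points of $\C P^1$. They include two disjoint clusters of five, braided by $\Pi(E_2)$ and $\Pi(E_3)$. The element $\sigma_{23}$ acts as a M\"obius involution exchanging the clusters. Its fixed locus in $\BB^9$ through the basepoint has dimension $5$. Configurations with an involution that fixes two of the twelve points depend on only $4$ parameters. So the involution fixes none of the points. We may therefore number them so that $\Pi(E_2)$ permutes $1,\dots,5$ and $\sigma_{23}$ acts as $w_0$. This defines $\phi$ on $\Pi(M_1)$ and gives (1).

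Define $\phi$ on $\Pi(E_1)$ by (2), using its values on $\Pi(E_2)$. The image is $\langle\n c_1,\dots,\n f_1\rangle$, which commutes with $S_{12}$, so $\phi$ is a homomorphism on $J_1$. It remains to check (2) on $\Pi(M_{12})$. This group commutes with $\sigma_{12}$ and with $\Pi(E_2)$. So its image lies in the symmetric group on $6,\dots,12$. That is $\langle\n a,\n b_3,\dots,\n f_3\rangle$, which $s(12)$ centralizes.

The image of $\phi$ contains the chain \eqref{e-chain} and $s(S_3)$, hence all the nodes. Since $B$ has trivial center, $\phi(z_L)=1$.
\end{proof}

Fix $K\cong L_3$ in $E_1$. Move the first component of the basepoint, within $E_1^\circ$, close to the line orthogonal to $K$. Let $\Br_4$ be the local braid group of $K$. It permutes four of five colliding points, so we may choose the path so that
\[
\phi(\Br_4)=S_4:=\langle\n d_1,\n e_1,\n f_1\rangle.
\]
This group commutes with $Y$. Write $J_K'\to J_K$ for the right-hand map in theorem~\ref{t-pushout}.

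\begin{lemma}[The map near the $10$-balls]\label{l-Q}
There is a homomorphism $\psi\colon J_K\to B$ that agrees with $\phi$ on $J'_K$.
\end{lemma}

\begin{proof}
First we find generators for $J'_K$. The space $Q_K\cap P$ is the union of the connected sets $Q_K\cap P_E$, where $E\supset K$ or $E\perp K$. By lemma~\ref{l-orbits}, $J_K'$ is generated by the groups of the pieces for $E_1$ and $E_2$, together with $\sigma_{23}\in\Pi(M_1)$.

The group of the first piece is generated by $\Pi(M_1)$, $\Br_4$ and $z_{E_1}=z_Lz_{M_1}^{-1}$. For the second piece we use the twelve points attached to $M_2$. Four of them form the cluster of $K$, inside the cluster of five belonging to $E_1$. The group of this piece is generated by $\Pi(E_2)$, $z_L$, $\Br_4$, and meridians $m_0,\dots,m_6$ that are half-twists along a chain of arcs joining the other eight points. Start the chain at the fifth point of the larger cluster, and keep its last six arcs outside that cluster. Then $m_1,\dots,m_6\in\Pi(M_{12})$. Both $\Pi(M_{12})$ and $\Pi(E_2)$ map into $\Pi(M_1)$. Therefore $J_K'$ is generated by
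\begin{equation}\label{e-gens}
\Br_4,\qquad z_L,\qquad\Pi(M_1),\qquad m_0.
\end{equation}

Next we define two maps on $J_K$. Its subgroup $\Br_4$ is normal. Every element acts on $\Br_4$ by an inner automorphism, because $\Aut K$ is generated by $W(K)$ and scalars. So $J_K$ is the product of $\Br_4$ and its centralizer. As $S_4$ has trivial center, $\phi|_{\Br_4}$ extends to a map $\psi_0\colon J_K\to S_4$ that kills this centralizer. In particular it kills the last three entries of \eqref{e-gens}.

The second map comes from $K^\perp\cong L_1\oplus L_4^2\oplus H$. A root of $L$ whose mirror cuts $F_K$ either lies in $K^\perp$, or projects to a norm $1$ vector, which is $\theta^{-1}$ times a root of $K^\perp$. So $F_K^\circ$ is the space described in section~\ref{ss-cubics}. Projection to it gives the monodromy $\mu\colon J_K\to O(V,q)$, which kills $\Br_4$ and $z_L$.

For each node $y$ of \eqref{e-chain} choose a meridian $m_y\in\Pi(M_1)$, using a chain of arcs through the points $1,\dots,12$. Then $\phi(m_y)=y$, and the $m_y$ and $z_{M_1}$ generate $\Pi(M_1)$. Their roots are nodal, so $\mu(m_y)$ is the transvection in a vector $v_y$ with $q(v_y)=1$. Half-twists along disjoint arcs commute. Those along adjacent arcs are the standard meridians at an $L_2$, hence at an $A_2$ singularity. So the $v_y$ have the same inner products as the vectors $u_y$ of section~\ref{ss-bimonster}. Since ten of these form a basis, there is an isometry $V_0\to V$ sending each $u_y$ to $v_y$. It gives an isomorphism $\iota\colon Y\to O(V,q)$. We define
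\[
\psi(g)=\psi_0(g)\cdot\iota^{-1}\mu(g).
\]

It remains to compare $\psi$ with $\phi$ on \eqref{e-gens}. They agree on $\Br_4$, on $z_L$ and on the $m_y$. The element $\mu(z_{M_1})$ commutes with the transvections in the $v_y$. So it fixes a basis and is trivial, as is $\phi(z_{M_1})$. Thus $\psi=\phi$ on $\Pi(M_1)$.

Finally, $\phi(m_0)$ is a transposition in the copy of $S_{12}$ on the first and third arms, with support disjoint from that of $S_4$. So it lies in $\langle\n b_1,\n a,\n b_3,\dots,\n f_3\rangle\subseteq Y$, and $\iota\phi(m_0)$ is a transvection. So is $\mu(m_0)$. Consider $m_1,\dots,m_6$ together with four standard meridians of $\Pi(E_2)$. On these $\iota\phi$ and $\mu$ agree, giving ten transvections with diagram $A_6A_4$. Their vectors form a basis of $V$. Both $\iota\phi(m_0)$ and $\mu(m_0)$ commute with nine of the ten and not with $\mu(m_1)$. This determines their vectors, so they are equal.
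\end{proof}

\begin{proof}[Proof of theorem~\ref{t-main}]
By theorem~\ref{t-pushout} and lemmas \ref{l-P} and~\ref{l-Q}, there is a surjection $\Pi(L)\to B$. It kills $z_L$, so it descends to $G$. The meridian $m_{\n a}$ maps to the involution $\n a$, and all meridians are conjugate. So $G/N$ surjects onto $B$. By \cite[Thm.~1.1]{AB3}, $G/N$ is isomorphic to $B$ or $\Z/2$. Therefore it is $B$.
\end{proof}

\appendix
\section{How some modular forms vanish along the flats}

\noindent
Here we construct the forms used in section~\ref{s-induction}. Borcherds \cite{Bo} found a modular form $\Phi$ of weight $12$ for the even unimodular lattice $I\!I_{26,2}$. Its zeros are simple and are the hyperplanes orthogonal to the norm $2$ vectors. Since $L_\Z\cong I\!I_{26,2}$, it restricts to a form on $\BB^{13}$ vanishing to order $3$ along each mirror and nowhere else \cite{A1}. We measure all orders of vanishing in units of $3$. So the order along a hyperplane is one sixth of the number of norm $2$ vectors that cut it out.

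Suppose a modular form on a flat vanishes only along hyperplanes, and $F$ is a subflat. Divide by linear equations for the hyperplanes containing $F$, with their multiplicities, and then restrict to $F$. This is the \emph{quasi-pullback} \cite{BKPS}. It is a modular form whose weight is increased by the number of linear factors removed. Its divisor is cut out by the remaining hyperplanes.

In particular we get a form $\Phi_F$ on every flat $F$. Its order along a hyperplane is the number of mirrors containing that hyperplane but not $F$. If $\dim F\geq2$, then every cusp of $F$ other than a Leech cusp lies on a hyperplane. So the zero set of $\Phi_F$ consists of all smaller strata except the Leech cusps.

We get more forms by embedding the same lattice in $I\!I_{26,2}$ in a second way. The resulting automorphic products are known; see \cite{Sc}. What we need is that their zeros cancel certain zeros of $\Phi_F$ exactly. We refer to \cite[Ch.~4]{CS} for the Coxeter--Todd lattice $K_{12}$ and the Barnes--Wall lattice $BW_{16}$.

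A primitive flat with root lattice $L_1^k$ has four kinds of hyperplane:
\[
\alpha\colon L_1^{k+1},\text{ primitive};\quad
\beta\colon L_1^{k+1},\text{ not primitive};\quad
\gamma\colon L_3L_1^{k-2};\quad
\delta\colon L_2L_1^{k-1}.
\]

\begin{lemma}[Coxeter--Todd forms]\label{l-CT}
Let $F_0$ be primitive with root lattice $L_1^k$, where $k=6$ or $7$. There is a modular form $f$ on $F_0$ vanishing exactly on the hyperplanes not of kind $\beta$. If $k=6$, there is also a form $g$ vanishing exactly on the hyperplanes orthogonal to roots of $(L_1^6)^\perp$.
\end{lemma}

\begin{proof}
The form $\Phi_{F_0}$ has weight $12+3k$. Its orders along the four kinds are $1$, $1$, $12-2$ and $4-1$.

Suppose $k=6$ and put $M=(L_1^6)^\perp$. The lattices $A_2^6$ and $K_{12}$ have rank $12$ and discriminant group $\F_3^6$, so their discriminant forms are isometric \cite{Ni}. Gluing $M_\Z$ to $K_{12}$ therefore gives $I\!I_{26,2}$. Let $g$ be the restriction of $\Phi$ to $F_0$ under this embedding. It is nonzero because $K_{12}$ has no norm $2$ vectors.

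The only nonzero vectors of norm ${}<2$ in $K_{12}^*$ are $756$ vectors of norm $4/3$. Two of them in one coset have inner product at most $-2/3$, so a coset contains at most three. Counting in $A_2^6$, the number of cosets of norm $4/3$ mod $2$ is $\binom62 2^2+\binom65 2^5=252$. So each contains exactly three. Hence the zeros of $g$ come from the roots of $M$, counted once, and the vectors of hermitian norm $1$ in $M^\vee$, counted three times.

If $v$ is such a norm $1$ vector then $\theta v$ is a root of $M$. The hyperplanes $v^\perp$ are those of kinds $\beta$ and $\gamma$. Kind $\alpha$ comes from the other roots of $M$. Kind $\delta$ is orthogonal to a vector of norm $2$, hence to none of norm $1$ or $3$. So $g$ has orders $1,4,4,0$, as claimed.

Suppose $k=7$, with roots $e_1,\dots,e_7$. Kind $\alpha$ does not occur, by lemma~\ref{l-glue}(2). Let $g_i$ be the quasi-pullback of the form $g$ attached to the six roots other than $e_i$. It has weight $15$. We compute its orders from those of $g$.

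A hyperplane of kind $\beta$ has a glue word involving five of the $e_i$. The order of $g_i$ is $1$ for these five and $4$ for the other two. For kind $\gamma$, the $L_3$ contains two of the $e_i$. The order is $4$ for the other five. For these two it is $1$, coming from the third root of the $L_3$ orthogonal to both. For kind $\delta$, the order is $3$ for the $e_i$ lying in the $L_2$, and $0$ for the rest. Altogether:
\[
\begin{array}{ll|cccc|c}
&&\alpha&\beta&\gamma&\delta&\text{weight}\\ \hline
k=6&\Phi_{F_0}&1&1&10&3&30\\
&g&1&4&4&0&12\\
&f=\Phi_{F_0}^4/g&3&0&36&12&108\\ \hline
k=7&\Phi_{F_0}&&1&10&3&33\\
&g_1\cdots g_7&&13&22&3&105\\
&f=\Phi_{F_0}^{13}/g_1\cdots g_7&&0&108&36&324
\end{array}
\]
The two quotients are holomorphic on $F_0$, hence are modular forms by Koecher's principle.
\end{proof}

\begin{lemma}[Barnes--Wall form]\label{l-BW}
Let $F_0$ be primitive with root lattice $L_2^4$. There is a modular form on $F_0$ vanishing exactly on its special hyperplanes.
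\end{lemma}

\begin{proof}
The lattices $D_4^4$ and $BW_{16}$ have rank $16$ and discriminant group $\F_2^8$, and their duals have integral norms. So their discriminant forms are isometric \cite{Ni}. Re-embed as before. The dual of $BW_{16}$ has minimal norm $2$. So the restriction of $\Phi$ vanishes only on the hyperplanes orthogonal to roots of $(L_2^4)^\perp$, to order $1$. These are the hyperplanes with root lattice $L_2^4L_1$, where $\Phi_{F_0}$ also has order $1$. The other hyperplanes have root lattice $L_3L_2^3$. Dividing $\Phi_{F_0}$ by the new form gives what we want, in weight $48$.
\end{proof}

\begin{lemma}[The forms needed for theorem~\ref{t-controlled}]\label{l-forms}
Let $F=F_R$ be primitive of type $(a,b)$, with $a+b\geq6$ or $b\geq4$. There is a modular form on $F$ whose zero set is a union of special and primitive hyperplanes, and contains every special subflat of $F$.
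\end{lemma}

\begin{proof}
By lemma~\ref{l-glue}, $b\leq4$ and $a+b\leq7$. Mark one root in each summand of $R$. Any set of marked roots spans a primitive sublattice. Throughout, $F'$ is a special subflat of $F$, and $C$ is a summand $L_3$ or $L_4$ of its root lattice. Since $F$ is ordinary, $C$ is not in the rational span of $R$. So if $C$ contains a marked root, then it also contains a root outside $R$ that is not orthogonal to the marked one.

\emph{Case $b\leq2$.} Let $F_0$ be the flat of all $k=a+b$ marked roots, and use the quasi-pullback of $f$ from lemma~\ref{l-CT}. An ordinary hyperplane of $F$ that is not primitive has type $(a+1,b)$, with ternary glue. It lies in only one mirror not containing $F$. That mirror cuts $F_0$ in a hyperplane of kind $\beta$, so our form does not vanish on it.

If $C$ contains a marked root, then the root of $C$ found above gives a hyperplane of $F_0$ of kind $\gamma$ or $\delta$. Otherwise $C\perp R$, and any root $r\in C$ gives one of kind $\alpha$. (A glue vector involving $r$ would have inner product a unit with another root of $C$.) Either way the form vanishes on $F'$.

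\emph{Case $b=3$.} Here $a=3$ or $4$. Let $F_0$ be the flat of six marked roots, including all those in summands $L_1$. Use the quasi-pullback of $g$. Its zeros are cut out by the roots outside $R$ that are orthogonal to these six. Such a root cannot enlarge a summand $L_1$ to $L_2$. So an ordinary hyperplane of zeros has type $(a+1,3)$, and it is primitive because $a<5$.

Since $F$ is ordinary, $C$ contains at most two marked roots. So it contains a root orthogonal to all the marked roots. No root of $R$ has this property, so the form vanishes on $F'$.

\emph{Case $b=4$.} Let $F_0$ be the flat of the summand $L_2^4$ of $R$, and restrict the form of lemma~\ref{l-BW}. Its zeros on $F$ are special hyperplanes. If $C$ were orthogonal to $L_2^4$, then $L$ would contain $L_2^4\oplus L_3$ with no glue at the prime $2$. The orthogonal complement would have rank $3$ and a discriminant module containing $\F_4^4$, which is impossible. So $C$ contains one of the four copies of $L_2$. The root of $C$ found above then gives a special hyperplane of $F_0$ containing $F'$.
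\end{proof}

\end{document}
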